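# Beating 1 − 1/e for spanning-tree maximization, and the exact threshold for log-determinant maximization

Claude

*Autonomous unpublished manuscript*

## Abstract

Li, Patterson, Yi and Zhang gave a nearly-linear-time algorithm that adds $k$ candidate edges to a connected graph and obtains a $1-1/e-\varepsilon\approx 0.632$ fraction of the largest possible increase in the logarithm of the number of spanning trees. We raise this ratio to $\alpha-\varepsilon$, where $\alpha=0.786\ldots$, still in nearly-linear time.

The same ratio is achievable in polynomial time for maximizing $\log\det(I+\sum_{i\in S}v_iv_i^\top)$ over $k$-subsets of arbitrary vectors. For that problem we prove that $\alpha$ is optimal unless $\mathsf{NP}\subseteq\mathsf{BPP}$. Under the same assumption, our reduction shows that the base $e$ in Nikolov's $e^{k+o(k)}$-approximation for the maximum subdeterminant is optimal.

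## 1. Introduction

Let $G$ be a connected graph with $n$ vertices, $m$ edges and positive edge weights. Let $\mathcal T(G)$ be its weighted number of spanning trees. In **spanning-tree maximization** we are also given $q$ weighted candidate edges and an integer $1\le k\le q$. We seek a set $S$ of at most $k$ candidates maximizing
$$f(S)=\log\frac{\mathcal T(G+S)}{\mathcal T(G)}.$$

Let $L$ be the Laplacian of $G$. If candidate $i$ has weight $w_i$ and signed incidence vector $\chi_i$, put $v_i=\sqrt{w_i}\,(L^{\dagger})^{1/2}\chi_i$. The matrix-tree theorem gives
$$f(S)=\log\det\Big(I+\sum_{i\in S}v_iv_i^\top\Big).$$
We call the same problem for arbitrary vectors $v_1,\dots,v_q$ **log-determinant maximization**. It is also known as Bayesian D-optimal design. In both problems, $\mathrm{OPT}$ denotes the optimum value.

### Previous results

- The greedy algorithm has ratio $1-1/e$ for both problems [NWF, KSHD].
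- For graphs, Li, Patterson, Yi and Zhang [LPYZ] obtain $1-1/e-\varepsilon$ in time $\tilde O(m\varepsilon^{-1}+(n+q)\varepsilon^{-3})$.
- Other guarantees are additive or instance-dependent [Nik, LFL+], require $k=\Omega(n/\varepsilon^2)$ [ALSW], or depend on curvature [SVW]. To my knowledge, no worst-case constant ratio above $1-1/e$ was known for either problem, even in polynomial time.
- For graphs, ratio $1-c$ is NP-hard for some small $c>0$ [LPYZ]. For vectors, Ohsaka [Ohs] gives the explicit hardness factor $1+10^{-10^{13}}$.
- For maximizing $\det\sum_{i\in S}u_iu_i^\top$ over $k$-subsets of vectors in $\mathbb R^k$, Nikolov [Nik] obtains a factor $e^{k+o(k)}$. The known hardness is $c^k$ for some $c>1$ [ÇM, DEFM], which leaves the base undetermined. See [BLSX] for a recent account.

### New results

All logarithms are natural. Define
$$h(t)=t-1-\log t,\qquad \psi(a)=\min_{0<t\le1}\big[\log(1+at)+h(t)\big],\qquad \alpha=\inf_{a>0}\frac{\psi(a)}{\log(1+a)}.$$
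The appendix shows that $0.786\le\alpha<0.7863$. The function $\psi(a)$ is the mean of $\log(1+ax)$ under the square Marchenko–Pastur law [VS], although we do not use this fact.

**Theorem 1.** For $0<\varepsilon\le 1/2$, a randomized algorithm for spanning-tree maximization returns a set $S$ with $|S|\le k$ such that, with high probability,
$$f(S)\ge(\alpha-\varepsilon)\,\mathrm{OPT}.$$
Its running time is $\tilde O(m\varepsilon^{-2}+(n+q)\varepsilon^{-4})+\varepsilon^{-O(1)}$. In particular, ratio $0.78$ is achievable in time $\tilde O(m+q)$ for every $k$.

In Theorem 1, time counts arithmetic operations, and $\tilde O$ hides factors polylogarithmic in the input length and $1/\varepsilon$.

**Theorem 2.** For rational vectors, log-determinant maximization has a deterministic $(\alpha-\varepsilon)$-approximation that runs in time polynomial in the input length and $1/\varepsilon$.

**Theorem 3.** Suppose $\mathsf{NP}\not\subseteq\mathsf{BPP}$, and fix a small $\varepsilon>0$. No randomized polynomial-time algorithm achieves any of the following:

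1. ratio $\alpha+\varepsilon$ for log-determinant maximization;
2. factor $(e-\varepsilon)^k$ for $\max_{|S|=k}\det\sum_{i\in S}u_iu_i^\top$, given $u_1,\dots,u_q\in\mathbb Q^k$;
3. factor $(\sqrt e-\varepsilon)^k$ for the volume of the largest simplex in the convex hull of given points in $\mathbb Q^k$.

Part 1 matches Theorem 2, and parts 2 and 3 match the algorithms of [Nik]. The hard instances consist of general vectors, so I do not claim that $\alpha$ is optimal for graphs. They show that any further improvement must use graph structure beyond the determinant formula.

### Ideas and credit

We use a one-parameter saddle-point relaxation, in the spirit of the capacity method of Gurvits [Gur] and Nikolov–Singh [NS].

- Section 3 rounds the relaxation without loss. The potential is the expected determinant under sampling with replacement, as in [Nik, SX]. The new point is that this value can be attained without repeating an element.
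- Section 4 finds a good fractional point by repeatedly running the threshold greedy algorithm of [BV, LPYZ] with small weights, while shrinking earlier choices.
- Section 5 rounds using a random spanning tree. The resulting distribution is the regularized determinantal process of Dereziński, Liang and Mahoney [DLM].
- Section 6 replaces each set of a hard coverage instance [Fei, FLT] by a random orthonormal basis of a coordinate subspace.

## 2. Preliminaries

We discard zero vectors and loops, reducing $k$ if necessary. For $y\in\mathbb R^q_{\ge0}$, define
$$M(y)=I+\sum_i y_iv_iv_i^\top,\qquad F(y)=\log\det M(y),$$
$$\tau_i(y)=v_i^\top M(y)^{-1}v_i,\qquad \ell(y)=\sum_i y_i\tau_i(y).$$
Thus $f(S)=F(\mathbf 1_S)$.

For graphs, let $G+y$ be $G$ with each candidate $i$ added as a separate edge of weight $y_iw_i$. Then $e^{F(y)}=\mathcal T(G+y)/\mathcal T(G)$. Moreover, $\tau_i(y)$ is $w_i$ times the effective resistance in $G+y$ between the endpoints of $i$.

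We use the following standard facts.

**(P1)** $F$ is concave and nondecreasing, and $F(0)=0$. Hence $F(cy)\ge cF(y)$ for $0\le c\le1$. The derivatives $\partial_iF=\tau_i$ are nonincreasing in $y$. Increasing $y_i$ by $c$ increases $F$ by $\log(1+c\tau_i(y))$. In particular, $f$ is monotone and submodular.

**(P2)** By Cauchy–Binet, $e^{F(y)}=\sum_T y^T\Delta_T$. Here $y^T=\prod_{i\in T}y_i$, and $\Delta_T\ge0$ is the Gram determinant of $(v_i)_{i\in T}$, with $\Delta_\emptyset=1$. So $F$ is convex in the variables $\log y_i$. For positive $z_i$, this gives
$$F\big((z_iy_i)_i\big)\ge F(y)+\sum_i y_i\tau_i(y)\log z_i. \tag{1}$$
Also, $0\le y_i\tau_i(y)\le1$.

**(P3)** We have $\ell(y)=\operatorname{tr}(I-M(y)^{-1})$. Hence $\ell(y)\le F(y)$, and $\ell(cy)\le c\,\ell(y)$ for $c\ge1$. Also, $0\le\partial_i\ell=v_i^\top M(y)^{-2}v_i\le\|v_i\|^2$.

### Graph algorithms

We use three published tools. Their failure probabilities can be made inverse-polynomial at polylogarithmic cost, and we take a union bound over all calls.

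**(T1)** [DKPRS] The effective resistances of $q$ vertex pairs can be estimated within $1\pm\eta$ in time $\tilde O(m+(n+q)\eta^{-2})$. If $\Sigma$ is the Schur complement of $L$ onto a given vertex set, a Laplacian $\tilde\Sigma$ with $e^{-\eta}\Sigma\preceq\tilde\Sigma\preceq e^{\eta}\Sigma$ can be computed in time $\tilde O(m+n\eta^{-2})$.

**(T2)** [LPYZ, Lemma 1.2] The routine AddAbove runs in time $\tilde O(m+(n+q)\eta^{-2})$ and simulates the following scan of $q$ candidates. Each candidate receives a $(1\pm\eta)$-estimate of its weight times its effective resistance in the current graph. It is added to the graph exactly when this estimate is at least a given threshold and a given budget is not yet exhausted.

**(T3)** [ALOVV] In a weighted graph with $m$ edges, a spanning tree can be sampled with probability proportional to its weight, up to total variation error $\eta$, in time $O(m\log m\log(m/\eta))$.

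### The relaxation

Let $P=\{x\in[0,1]^q:\sum_ix_i=k\}$. For $x\in P$, define
$$H(x)=\min_{0<t\le1}\big[F(tx)+k\,h(t)\big].$$
Note that $h$ is nonnegative and decreasing on $(0,1]$.

Fix an optimal set $O$ with $|O|=k$, and let $\lambda_1,\dots,\lambda_k$ be the eigenvalues of its Gram matrix. For every $t\in(0,1]$, the definition of $\alpha$ gives
$$F(t\mathbf 1_O)+k\,h(t)=\sum_{j=1}^k\big[\log(1+t\lambda_j)+h(t)\big]\ge\alpha\sum_{j=1}^k\log(1+\lambda_j)=\alpha\,\mathrm{OPT}. \tag{2}$$
This is the only step of the algorithms that loses more than $O(\varepsilon)\,\mathrm{OPT}$.

## 3. Rounding without loss

**Proposition 4.** Given $x\in P$, one can find in deterministic polynomial time a $k$-element set $S$ with $f(S)\ge H(x)$.

Write $(r)_j=r(r-1)\cdots(r-j+1)$. Let $e_j(X)$ denote the $j$th elementary symmetric function of the eigenvalues of $X$.

A *state* $(S,p)$ consists of a set $S$ with $r:=k-|S|\ge1$ and a probability vector $p$, supported outside $S$, with $p_i\le1/r$ for all $i$. Its potential is
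$$W(S,p)=\sum_{j=0}^r (r)_j\,[z^j]\det\Big(M(\mathbf 1_S)+z\sum_ip_iv_iv_i^\top\Big),$$
where $[z^j]$ extracts a coefficient. The initial state is $(\emptyset,x/k)$.

The first lemma is a form of Gurvits's univariate capacity inequality. We include a proof.

**Lemma 5.** $\log W(\emptyset,x/k)\ge H(x)$.

*Proof.* Let $X=\frac1k\sum_i x_iv_iv_i^\top$, and expand
$$e^z\det(I+zX)=\sum_{s\ge0}W_s\frac{z^s}{s!}.$$
Then $W_s=\sum_j(s)_je_j(X)$. This sequence is positive and nondecreasing, and $W_k=W(\emptyset,x/k)$.

Apply Newton's inequalities to the real-rooted polynomial $(1+z/N)^N\det(I+zX)$ and let $N\to\infty$. This shows that $(W_s)$ is log-concave.

Put $t=W_k/W_{k+1}\in(0,1]$. Log-concavity gives $W_s\le W_kt^{k-s}$ for all $s\ge 0$. Substituting $z=kt$ yields
$$e^{kt+F(tx)}\le W_k\,t^ke^k.$$
That is, $\log W_k\ge F(tx)+kh(t)\ge H(x)$. ∎

**Lemma 6.** Let $(S,p)$ be a state with $r\ge2$. For $i$ with $p_i>0$, obtain $p^{(i)}$ from $p$ by setting coordinate $i$ to zero and dividing by $1-p_i$. Then each $(S\cup\{i\},p^{(i)})$ is a state, and for at least one such $i$,
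$$W(S\cup\{i\},p^{(i)})\ge W(S,p).$$

*Proof.* The entries of $p^{(i)}$ are at most $\frac{1/r}{1-1/r}=\frac1{r-1}$, which proves the first claim.

Multiply all vectors by $M(\mathbf 1_S)^{-1/2}$ and divide both potentials by $\det M(\mathbf 1_S)$. This replaces $M(\mathbf 1_S)$ by $I$. Set
$$X=\sum_ip_iv_iv_i^\top,\qquad C_j=(r)_j\,e_j(X),\qquad \bar C_j=\sum_{l=j}^rC_l.$$
The current potential is $W=\sum_{j=0}^r C_j$.

*Choice of $i$.* Each $C_j$ is homogeneous of degree $j$ in $p$. By Euler's identity,
$$\sum_ip_i\sum_{j=1}^r\frac{\partial C_j}{\partial p_i}=\sum_{j=1}^r jC_j=\sum_{j=1}^r\bar C_j.$$
So we can choose $i$ with $p_i>0$ such that the numbers $B_j=\partial C_j/\partial p_i$ satisfy
$$\sum_{j=1}^r(B_j-\bar C_j)\ge0. \tag{3}$$

*The change in potential.* Write $v=v_i$, $X_0=X-p_ivv^\top$ and $u=1/(1-p_i)$. The determinant is affine in a rank-one term, so
$$\det(I+zX_0+c\,vv^\top)=a(z)+c\,b(z)$$
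for polynomials $a,b$ with nonnegative coefficients $a_j,b_j$. With $b_{-1}=0$, we have
$$B_j=(r)_jb_{j-1},\qquad C_j=(r)_ja_j+p_iB_j.$$

The polynomial defining the new potential $W'$ is $a(uz)+b(uz)$. Put $\phi_j=(1-j/r)u^j$. Then
$$W'=\sum_{j=0}^{r-1}(r-1)_j\,u^j(a_j+b_j)=\sum_{j=0}^r\phi_j(C_j-p_iB_j)+\sum_{j=1}^r\frac{u^{j-1}}rB_j.$$
For $1\le j\le r$, direct calculation gives
$$d_j:=\phi_{j-1}-\phi_j=\frac{u^{j-1}}r-p_i\phi_j=\frac{u^j}r\big(1-p_i(r-j+1)\big).$$
Since $\phi_j=1-d_1-\dots-d_j$, it follows that
$$W'-W=\sum_{j=1}^r d_j\,(B_j-\bar C_j). \tag{4}$$
Because $p_i\le1/r$, the sequence $(d_j)$ is nonnegative and nondecreasing.

*The signs of $B_j-\bar C_j$.* Let $\rho=\min(r,\operatorname{rank}X)\ge1$. For $j>\rho$ we have $C_j=\bar C_j=0$. We also have $B_j=0$ there, since $p_iB_j\le C_j$. We claim that $B_j/\bar C_j$ is nondecreasing for $1\le j\le\rho$.

Let $\lambda=(\lambda_l)$ list the positive eigenvalues of $X$, with orthonormal eigenvectors $\xi_l$. Let $\lambda_{-l}$ be this list with $\lambda_l$ omitted. The vector $v$ lies in the range of $X$, and $b(z)=v^\top\operatorname{adj}(I+zX)\,v$. Hence
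$$\frac{B_j}{C_j}=\sum_l\langle v,\xi_l\rangle^2\,\frac{e_{j-1}(\lambda_{-l})}{e_j(\lambda)}=\sum_l\frac{\langle v,\xi_l\rangle^2}{\lambda_l+e_j(\lambda_{-l})/e_{j-1}(\lambda_{-l})}.$$
By Newton's inequalities, each denominator on the right is nonincreasing in $j$. So $B_j/C_j$ is nondecreasing.

The sequence $(C_j)$ is a product of two log-concave sequences. Therefore $\bar C_j/C_j=\sum_{s\ge0}C_{j+s}/C_j$ is nonincreasing. This proves the claim.

By the claim and (3), there is an index $j_0$ such that $B_j-\bar C_j\le0$ for $j<j_0$ and $B_j-\bar C_j\ge0$ for $j\ge j_0$. Then (4) and (3) give
$$W'-W\ge d_{j_0}\sum_{j=1}^r(B_j-\bar C_j)\ge0.\qquad∎$$

*Proof of Proposition 4.* Start from $(\emptyset,x/k)$. While $r\ge2$, move to the successor state with the largest potential. When $r=1$, we have $W(S,p)=\sum_ip_ie^{f(S\cup\{i\})}$, and we add the best $i$. Lemmas 5 and 6 give the guarantee.

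Each potential is computed from a characteristic polynomial. The vector $p$ is always a normalized restriction of $x$, so bit lengths remain polynomial. ∎

## 4. Finding a good fractional point

Fix $\delta=1/\lceil25/\varepsilon\rceil\le1/50$. Running times in this section refer to graphs.

### 4.1 A greedy subroutine

**Lemma 7.** Given $y\ge0$ and $c>0$, one can find in time $\tilde O(m\delta^{-1}+(n+q)\delta^{-3})$ a $k$-element set $R$ such that $y^+=y+c\mathbf 1_R$ satisfies
$$F(y^+)-F(y)\ge(1-\delta)\sum_{i\in O}\log\big(1+c\,\tau_i(y^+)\big). \tag{5}$$
In the same time one can estimate $f(S)$ within $1\pm\delta$, for any given $S$.

*Proof.* Let $\eta$ be a sufficiently small constant multiple of $\delta$. We build $R$ from the empty set, working in $G+y$ with candidate weights $cw_i$. The *gain* of $i\notin R$ is $\log(1+c\tau_i(y+c\mathbf 1_R))$. Gains only decrease as $R$ grows.

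A *pass at level* $\theta$ runs (T2) on the candidates outside $R$, with threshold $e^\theta-1$ and budget $k-|R|$. By concavity of $\log(1+\cdot)$:

- an accepted edge has gain at least $\theta/(1+\eta)$;
- an edge rejected while budget remains has gain at most $\theta/(1-\eta)$.

Let $g$ be the largest initial gain, and use (T1) to find $\theta_0\in[g,2g]$. Make passes at levels $\theta_j=(1-\eta)^j\theta_0$. Stop when $|R|=k$, or after the first pass whose level is at most $\eta\theta_0/k$. Then pad $R$ arbitrarily to size $k$. There are $\tilde O(1/\eta)$ passes.

During pass $j$, all gains are at most $\theta_j/(1-\eta)^2$. So an edge accepted in that pass has gain $(1\pm O(\eta))\theta_j$, which is at least $1-O(\eta)$ times the largest current gain. Some edge is accepted, since otherwise the last pass would give $g\le2\eta g/(1-\eta)$. Thus $\Gamma:=F(y^+)-F(y)\ge g/2$. If padding occurs, all gains at that point are $O(\eta\Gamma/k)$.

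Match $O$ bijectively with $R$, fixing $O\cap R$. Each $o\in O$ is still outside $R$ just before its partner is inserted. At that moment its gain is at least $\log(1+c\tau_o(y^+))$. Summing over the pairs gives
$$\sum_{o\in O}\log(1+c\tau_o(y^+))\le(1+O(\eta))\,\Gamma,$$
which proves (5).

To estimate $f(S)$, run the same procedure with $y=0$, $c=1$, candidate set $S$ and budget $|S|$. Then $\Gamma=f(S)$, and the levels at which edges were accepted sum to $(1\pm O(\eta))\Gamma$. ∎

For general vectors, the exact greedy algorithm satisfies (5), by the same matching argument.

### 4.2 A fixed value of $t$

The gradient of $F$ can be arbitrarily large. The next inequality replaces it by the logarithmic gains that the greedy subroutine controls.

**Lemma 8.** For all $y\ge0$ and $t>0$,
$$F(t\mathbf 1_O)\le F(y)-\ell(y)+\frac{1+\delta}{\delta}\sum_{i\in O}\log\big(1+\delta t\,\tau_i(y)\big).$$

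*Proof.* Put $u_i=\delta t\tau_i(y)$. Let $y^\circ_i=t/(1+u_i)$ for $i\in O$, and $y_i^\circ=0$ otherwise. Apply (1) at $t\mathbf 1_O$, where $t\tau_i(t\mathbf 1_O)\le1$ for $i\in O$. This gives
$$F(t\mathbf 1_O)\le F(y^\circ)+\sum_{i\in O}\log(1+u_i).$$
Concavity at $y$ gives
$$F(y^\circ)\le F(y)-\ell(y)+\frac1\delta\sum_{i\in O}\frac{u_i}{1+u_i}.$$
Finally, $u/(1+u)\le\log(1+u)$ for $u\ge0$. ∎

**Lemma 9.** For any $t\in(0,1]$, using $O(\delta^{-1}\log(1/\delta))$ calls to Lemma 7, one can find $y(t)\in tP$ with $O(k\delta^{-1}\log(1/\delta))$ nonzero coordinates and
$$F(y(t))\ge(1-5\delta)F(t\mathbf 1_O).$$

*Proof.* Let $y^0$ be any vertex of $tP$. Given $y^s$, apply Lemma 7 to $(1-\delta)y^s$ with $c=\delta t$. This produces
$$y^{s+1}=(1-\delta)y^s+\delta t\,\mathbf 1_{R_s}\in tP.$$
Write $F^*=F(t\mathbf 1_O)$, $a_s=F((1-\delta)y^s)$, $F'=F(y^{s+1})$ and $\ell'=\ell(y^{s+1})$. Let $\beta=\delta(1-2\delta)$.

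Since $\beta(1+\delta)/\delta\le1-\delta$, inequality (5) and Lemma 8 give
$$F'-a_s\ge\beta\,(F^*-F'+\ell').$$
By (1),
$$a_{s+1}\ge F'+\ell'\log(1-\delta)\ge F'-(\delta+\delta^2)\ell'.$$
Add these inequalities and use $\ell'\le F'\le a_{s+1}/(1-\delta)$. We obtain
$$a_{s+1}-a_s\ge\beta(F^*-F')-3\delta^2\ell'\ge\beta F^*-\gamma a_{s+1},\qquad\text{where }\gamma=\frac{\delta(1+\delta)}{1-\delta}.$$

Put $a^*=\beta F^*/\gamma\ge(1-4\delta)F^*$. The last inequality says that $a^*-a_{s+1}\le(a^*-a_s)/(1+\gamma)$. After $s=\lceil2\delta^{-1}\log(1/\delta)\rceil$ rounds,
$$F(y^s)\ge a_s\ge(1-\delta)a^*\ge(1-5\delta)F^*.$$
Each round adds at most $k$ coordinates to the support. ∎

### 4.3 Choosing $t$

Compute an upper bound $\Lambda$ on $1+\max_i\|v_i\|^2$ that is within a factor 2 of this value. Let $t_j=(1+\delta)^{-j}$, and let $J$ be the least integer with $t_J\le\delta/\Lambda$. Then $\log J=\tilde O(1)$.

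We use the following **bisection** three times. Let $\kappa$ be a function for which we can compute estimates $\hat\kappa\in[\kappa/(1+\delta),\kappa]$. Suppose a sequence of points has $\kappa\ge k$ at its first point and $\kappa\le(1+\delta)k$ at its last. Binary search with the test $\hat\kappa\ge k$ then finds two consecutive points, with $\kappa\ge k$ at the first and $\kappa\le(1+\delta)k$ at the second. Only the endpoints and the queried points need to be constructed.

**Proposition 10.** In time $\tilde O(m\delta^{-2}+(n+q)\delta^{-4})$ one can find $x\in P$ with $O(k\delta^{-1}\log(1/\delta))$ nonzero coordinates and
$$H(x)\ge(\alpha-12\delta)\,\mathrm{OPT}.$$

*Proof.* Let $\kappa(y)=\|y\|_1+\ell(y)$, which can be estimated by (T1). By (P3), $\kappa$ is nondecreasing, and for $c\ge1$ and $y'\ge0$,
$$\kappa(cy)\le c\,\kappa(y),\qquad\kappa(y+y')\le\kappa(y)+\Lambda\|y'\|_1.$$

*First bisection.* We have $\kappa(y(t_0))\ge k$ and $\kappa(y(t_J))\le\delta k$. Bisection finds $y'=y(t_j)$ and $y''=y(t_{j+1})$ with $\kappa(y')\ge k$ and $\kappa(y'')\le(1+\delta)k$.

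*Second bisection.* Let $z_l=t_ly'+(1-t_l)y''$ for $0\le l\le J$, and let $z_{J+1}=y''$. Find $l$ with $\kappa(z_l)\ge k$ and $\kappa(z_{l+1})\le(1+\delta)k$.

If $l<J$, then $z_l\le(1+\delta)z_{l+1}$ coordinatewise. If $l=J$, then $\kappa(z_l)\le\kappa(y'')+\delta k$. In both cases $y:=z_l$ satisfies
$$k\le\kappa(y)\le(1+3\delta)k.$$
Since $P$ is convex, $y=tx$ for some $x\in P$ and $t\in[t_{j+1},t_j]$. By (P1) and Lemma 9,
$$F(y)\ge(1-5\delta)F(t_{j+1}\mathbf 1_O)\ge(1-6\delta)F(t\mathbf 1_O). \tag{6}$$

*Bounding $H(x)$.* Put $c=k/\kappa(y)\in[1/(1+3\delta),1]$. Then $c\,\ell(y)=k(1-ct)$. For every $s\in(0,1]$, inequality (1) gives
$$F(sx)+kh(s)\ge cF(sx)+kh(s)\ge cF(y)+k(1-ct)\log(s/t)+kh(s).$$
The right side is minimized at $s=ct$. Using $\ell(y)\le F(y)$ and $h(ct)\ge h(t)$, we get
$$H(x)\ge cF(y)+c\,\ell(y)\log c+kh(ct)\ge(1-6\delta)F(y)+kh(t).$$
By (6) and (2), this is at least $(1-12\delta)\alpha\,\mathrm{OPT}$.

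The procedure uses $\tilde O(1)$ calls to Lemma 9 and to (T1). ∎

**Proof of Theorem 2.** Run the procedure of Proposition 10 with exact greedy steps and exact values of $\kappa$. Since $J$ is polynomial in the input length and $1/\delta$, all points involved are rational with polynomial bit length. Then apply Proposition 4. ∎

## 5. Rounding in nearly-linear time: proof of Theorem 1

Take $x$ from Proposition 10. We treat small and large budgets separately.

### Case 1: $k<\delta^{-2}$

The support of $x$ has size $\delta^{-O(1)}$. Discard all other candidates. Let $\Sigma$ be the Schur complement of $L$ onto the endpoints of the remaining ones. Their Gram matrix is
$$K_{ij}=\sqrt{w_iw_j}\;\chi_i^\top\Sigma^\dagger\chi_j.$$

Compute $\tilde\Sigma$ by (T1) with $\eta=\delta$. Define $\tilde K$ by the same formula, with $e^{-\delta}\tilde\Sigma^\dagger$ in place of $\Sigma^\dagger$. Then $e^{-2\delta}K\preceq\tilde K\preceq K$.

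With $Y=\operatorname{diag}(y)$, we have $F(y)=\log\det(I+Y^{1/2}KY^{1/2})$. So by (P1), the function $\tilde F$ defined by $\tilde K$ satisfies $(1-2\delta)F\le\tilde F\le F$.

Apply Proposition 4 to vectors with Gram matrix $\tilde K$. This takes $\delta^{-O(1)}$ operations and returns a set $S$ with
$$f(S)\ge\tilde F(\mathbf 1_S)\ge(1-2\delta)H(x)\ge(\alpha-14\delta)\,\mathrm{OPT}.$$

### Case 2: $k\ge\delta^{-2}$

For a value $t\in(0,1]$ chosen below, put $y=tx$ and perform the following experiment.

1. Sample a weighted random spanning tree of $G+y$. Let $T$ be its set of candidate edges.
2. Form $S\supseteq T$ by adding each other candidate $i$ independently with probability $y_i$.
3. If $|S|>k$, let $S'$ be a uniformly random $k$-subset of $S$. Otherwise let $S'=S$.

We first analyze the experiment with an exact tree sampler.

**The distribution of $S$.** Comparing coefficients in $\mathcal T(G+y)/\mathcal T(G)=\sum_Ty^T\Delta_T$ shows that $\Pr[T]=y^T\Delta_Te^{-F(y)}$. Summing over $T\subseteq S$ gives
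$$\Pr[S]=e^{f(S)-F(y)}\prod_{i\in S}y_i\prod_{i\notin S}(1-y_i). \tag{7}$$

We have $\Pr[i\in T]=y_i\tau_i(y)$. For $i\ne j$, the events $i\in T$ and $j\in T$ have covariance $y_iy_j\partial_i\partial_jF(y)\le0$. Step 2 multiplies this covariance by $(1-y_i)(1-y_j)$. Hence
$$\mathbb E|S|=\nu(t):=t\sum_ix_i\big(1+(1-tx_i)\tau_i(tx)\big),\qquad\operatorname{Var}|S|\le\nu(t).$$

**The choice of $t$.** We have $\nu(1)\ge k$ and $\nu(t_J)\le\delta k$, and $\nu$ can be estimated by (T1). Moreover, $\nu(t)/t$ is nonincreasing, so $\nu(t_j)\le(1+\delta)\nu(t_{j+1})$. Bisection over $t_0,\dots,t_J$ therefore finds $t$ with
$$k\le\nu(t)\le(1+3\delta)k.$$

**The value of $S$.** By (7),
$$\mathbb E\big[e^{-f(S)}t^{-|S|}\big]=e^{-F(y)}\prod_i\big(1+(1-t)x_i\big)\le e^{-F(y)+(1-t)k}.$$
Jensen's inequality and $\mathbb E|S|\ge k$ give
$$\mathbb Ef(S)\ge F(tx)-(1-t)k+k\log(1/t)=F(tx)+kh(t)\ge H(x).$$

**The loss in step 3.** If $|S|>k$, submodularity gives
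$$\mathrm{OPT}\ge\mathbb E[f(S')\mid S]\ge\frac k{|S|}f(S).$$
So the expected loss given $S$ is at most $(|S|-k)f(S)/|S|\le(|S|-k)\,\mathrm{OPT}/k$. Since $k\ge\delta^{-2}$,
$$\mathbb E(|S|-k)_+\le3\delta k+\sqrt{2k}\le5\delta k.$$
Thus $\mathbb Ef(S')\ge(\alpha-17\delta)\,\mathrm{OPT}$.

**High probability.** We always have $0\le f(S')\le\mathrm{OPT}$. Using (T3) with error $\delta$ therefore lowers the expectation by at most $\delta\,\mathrm{OPT}$. By the same bounds, one experiment gives $f(S')\ge(\alpha-19\delta)\,\mathrm{OPT}$ with probability at least $\delta$.

Repeat the experiment $\tilde O(1/\delta)$ times. Estimate each value by Lemma 7, and return the set with the largest estimate. With high probability its value is at least $(\alpha-21\delta)\,\mathrm{OPT}\ge(\alpha-\varepsilon)\,\mathrm{OPT}$. The total time is $\tilde O(m\delta^{-2}+(n+q)\delta^{-4})$. ∎

## 6. Matching hardness: proof of Theorem 3

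We use two published results.

**Coverage** (Feige, Lovász and Tetali [FLT], building on [Fei]). Fix any constants $c_0,\eta_0>0$. The input is an integer $p$ and subsets $A_1,\dots,A_N$ of a finite set $\Omega$, each of size $|\Omega|/p$. It is NP-hard to distinguish the following cases.

- *Yes:* some $p$ of the sets partition $\Omega$.
- *No:* for every $j\le c_0p$, any $j$ of the sets cover at most a $1-(1-1/p)^j+\eta_0$ fraction of $\Omega$.

Given $\eta>0$, take $\eta_0=\eta/2$ and $c_0=\log(1/\eta)$. Instances with bounded $p$ can be decided by enumeration, so we may assume $p$ is large. In the No case we then have, for every $R\subseteq[N]$,
$$\text{the fraction of }\Omega\text{ not covered by }(A_i)_{i\in R}\text{ is at least }e^{-|R|/p}-\eta. \tag{8}$$
For $|R|>c_0p$ this is trivial, because the right side is negative.

**Concentration** [Mec, Theorem 5.17]. Let $U_1,\dots,U_N$ be independent Haar-random elements of $SO(D)$, with $D\ge3$. Let $\Phi$ be $K$-Lipschitz for the metric $(\sum_i\|U_i-U_i'\|_F^2)^{1/2}$. Then, for an absolute constant $c_1>0$ and all $s>0$,
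$$\Pr[\Phi\ge\mathbb E\Phi+s]\le\exp(-c_1Ds^2/K^2).$$

**Proposition 11.** Fix $a,\zeta>0$. For sufficiently small $\eta$, there is a randomized polynomial-time reduction from the coverage problem to unit vectors $u_1,\dots,u_q\in\mathbb R^k$ with the following properties.

- In the Yes case, some $k$ of the vectors are orthonormal.
- In the No case, with probability at least $1-2^{-k}$, every $k$-element set $S$ satisfies
$$\Phi_S:=\log\det\Big(I+a\sum_{j\in S}u_ju_j^\top\Big)\le k\,(\psi(a)+\zeta).$$

*Proof.* Let $b$ be a polynomially large integer, chosen in Step 4. Work in $\mathbb R^{\Omega\times[b]}$, which has dimension $k=b|\Omega|$. Put $D=k/p$.

The coordinate subspace $\mathbb R^{A_i\times[b]}$ has dimension $D$. Let $\Pi_i$ be the projection onto it. Choose an orthonormal basis of this subspace using an independent Haar-random $U_i\in SO(D)$, and call this basis *block* $i$. The instance consists of all $q=ND$ vectors.

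In the Yes case, the blocks of a partition form an orthonormal basis of $\mathbb R^k$.

Now assume the No case. Fix a set $S$ of $k$ indices, with $x_iD$ of them in block $i$. Thus $0\le x_i\le1$ and $\sum_ix_i=p$. Let $t$ attain the minimum defining $\psi(a)$, and set
$$\sigma_i=1-(1-t)x_i,\qquad y_i=\frac{tx_i}{\sigma_i}\in[0,x_i],\qquad Y_\omega=\sum_{i:\,\omega\in A_i}y_i\quad(\omega\in\Omega).$$
Since $1-y_i=(1-x_i)/\sigma_i$, the relative entropy between Bernoulli distributions is
$$\mathrm{KL}(x_i\|y_i)=\log\sigma_i-x_i\log t.$$
Below, $\mathbb E_\omega$ denotes the uniform average over $\Omega$.

**Step 1: the expected determinant.** Let $S'$ contain each index of block $i$ independently with probability $y_i$. The determinant is affine in each rank-one term. So for every choice of bases,
$$\mathbb E_{S'}\,e^{\Phi_{S'}}=\det\Big(I+a\sum_iy_i\Pi_i\Big)=\prod_{\omega\in\Omega}(1+aY_\omega)^b.$$

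By the standard binomial estimate, $S'$ has exactly $x_iD$ indices in every block $i$ with probability at least
$$\prod_{i=1}^N\frac{e^{-D\,\mathrm{KL}(x_i\|y_i)}}{D+1}.$$
For each such $S'$, Haar invariance gives $\mathbb E_Ue^{\Phi_{S'}}=\mathbb E_Ue^{\Phi_S}$. Keep only these terms in the expectation over $S'$, and use $\mathbb E_U\Phi_S\le\log\mathbb E_Ue^{\Phi_S}$. This yields
$$\frac{\mathbb E_U\Phi_S}k\le\mathbb E_\omega\log(1+aY_\omega)+\frac1p\sum_i\log\sigma_i-\log t+\frac{N\log(D+1)}k. \tag{9}$$

**Step 2: comparison with a compound Poisson variable.** Let $Z=\sum_iy_i\xi_i$, where the $\xi_i$ are independent Poisson variables of mean $1/p$.

Fix $s>0$, and let $R$ contain each $i$ independently with probability $1-e^{-sy_i}$. A point $\omega$ is left uncovered with probability $e^{-sY_\omega}$. By (8) and Jensen's inequality,
$$\mathbb E_\omega e^{-sY_\omega}\ge\exp\Big(-\frac1p\sum_i(1-e^{-sy_i})\Big)-\eta=\mathbb Ee^{-sZ}-\eta.$$
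Also, $\mathbb E_\omega Y_\omega=\sum_iy_i/p\le1$, so $\mathbb E_\omega e^{-sY_\omega}\ge1-s$. Therefore
$$\mathbb Ee^{-sZ}-\mathbb E_\omega e^{-sY_\omega}\le\min(\eta,s)\le\sqrt{\eta s}.$$
Now use the identity $\log(1+aY)=\int_0^\infty(1-e^{-sY})e^{-s/a}\,ds/s$. It gives
$$\mathbb E_\omega\log(1+aY_\omega)\le\mathbb E\log(1+aZ)+\sqrt{\pi a\eta}. \tag{10}$$

**Step 3: bounding the Poisson term.** For $\lambda\in[0,1]$, let
$$Z_\lambda=(1-\lambda)t+\sum_iy_i\xi_i(\lambda),$$
where the $\xi_i(\lambda)$ are independent Poisson variables of mean $\lambda/p$. Then $Z_0=t$, and $Z_1$ has the law of $Z$.

Put $\Theta=a/(1+aZ_\lambda)$. If $\xi$ is Poisson with mean $\mu$, then $\frac d{d\mu}\mathbb Eg(\xi)=\mathbb E[g(\xi+1)-g(\xi)]$. Together with $\sum_ix_i=p$, this gives
$$\frac d{d\lambda}\mathbb E\log(1+aZ_\lambda)=\frac1p\sum_i\mathbb E\big[\log(1+y_i\Theta)-tx_i\Theta\big].$$
Since $\log z\le z-1$,
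$$\log(1+y_i\Theta)+\log\sigma_i=\log(\sigma_i+tx_i\Theta)\le tx_i\Theta-(1-t)x_i.$$
So the derivative is at most $-(1-t)-\frac1p\sum_i\log\sigma_i$. Integrating over $\lambda$, we obtain
$$\mathbb E\log(1+aZ)\le\log(1+at)-(1-t)-\frac1p\sum_i\log\sigma_i. \tag{11}$$

When we combine (9), (10) and (11), the terms $\log\sigma_i$ cancel:
$$\frac{\mathbb E_U\Phi_S}k\le\psi(a)+\sqrt{\pi a\eta}+\frac{N\log(D+1)}k. \tag{12}$$

**Step 4: all sets simultaneously.** Let $V$ be the $k\times k$ matrix with columns $(u_j)_{j\in S}$. The gradient of $\log\det(I+aVV^\top)$ with respect to $V$ is $2a(I+aVV^\top)^{-1}V$. Its singular values have the form $2as/(1+as^2)\le\sqrt a$. Hence $\Phi_S$ is $\sqrt{ak}$-Lipschitz as a function of $V$, and therefore as a function of $(U_1,\dots,U_N)$.

There are at most $(ND)^k$ sets $S$. By concentration and a union bound,
$$\Pr\big[\exists S:\ \Phi_S>\mathbb E_U\Phi_S+\eta k\big]\le(ND)^k\exp(-c_1D\eta^2k/a).$$
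Since $k\ge D\ge b$, we can choose $b$ polynomial in $N$ so that
$$c_1D\eta^2/a\ge\log(2ND)\qquad\text{and}\qquad N\log(D+1)\le\eta k.$$
The failure probability is then at most $2^{-k}$. By (12), it remains only to choose $\eta$ with $\sqrt{\pi a\eta}+2\eta\le\zeta$. ∎

**Finite precision.** Haar-random bases can be generated by orthonormalizing Gaussian matrices. Except with exponentially small probability, this gives rational approximations within $2^{-k}$ per entry in polynomial time. By the Lipschitz bound, every $\Phi_S$ changes by $o(1)$ as $k\to\infty$. In the Yes case, the Gram determinant of the orthonormal set remains $1-o(1)$. We can make $k$ as large as needed by increasing $b$, so rounding does not affect the gaps below.

**Proof of Theorem 3.**

*Part 1.* Choose $a$, the square of a rational number, with $\psi(a)/\log(1+a)<\alpha+\varepsilon/2$. Let $\zeta=\frac\varepsilon4\log(1+a)$ and $v_j=\sqrt a\,u_j$. In the Yes case, $\mathrm{OPT}\ge k\log(1+a)$. In the No case,
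$$\mathrm{OPT}\le(\alpha+3\varepsilon/4)\,k\log(1+a).$$
An $(\alpha+\varepsilon)$-approximation would distinguish the two cases.

*Part 2.* For $a\ge1$, substituting $t=a^{-1/2}$ gives $\psi(a)\le\log a-1+2a^{-1/2}$. Take $a=\zeta^{-2}$. In the No case, every $k$-element set $S$ satisfies
$$\det\sum_{j\in S}u_ju_j^\top\le a^{-k}e^{\Phi_S}\le e^{-(1-3\zeta)k}.$$
In the Yes case the optimum is $1$. Choose $\zeta$ so that $e^{1-3\zeta}>e-\varepsilon$.

*Part 3.* Use the points $0,u_1,\dots,u_q$ from part 2. In the Yes case there is a simplex of volume $1/k!$.

Some largest simplex has all its vertices among the given points. Its volume times $k!$ is at most the sum of $k+1$ absolute determinants, each formed from $k$ of its vertices. So in the No case every simplex has volume at most $(k+1)e^{-(1-3\zeta)k/2}/k!$. For small $\zeta$ and large $k$, the gap exceeds $(\sqrt e-\varepsilon)^k$. ∎

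## Appendix: the value of $\alpha$

The minimizer in the definition of $\psi(a)$ is the solution $t\in(0,1)$ of $at^2=1-t$. At this point, $1+at=1/t$ and $1+a=(1-t+t^2)/t^2$. Hence
$$\alpha=\inf_{0<t<1}\frac{2\log(1/t)-(1-t)}{2\log(1/t)+\log(1-t+t^2)}.$$
At $t=0.31$ the ratio is $0.78620\ldots$, so $\alpha<0.7863$.

For the lower bound, let $c=0.786$, and let $g(t)$ be the numerator minus $c$ times the denominator. Then $g(1)=0$, and
$$g'(t)=\frac{\varphi(1-t)}{t(1-t+t^2)},\qquad\text{where }\varphi(s)=-s^3+cs-(1-c).$$
The function $\varphi$ is concave on $[0,1]$. It satisfies $\varphi(0)<0$, $\varphi(0.689)=0.00047\ldots$ and $\varphi(0.690)=-0.000169$.

So as $t$ increases, $g$ first decreases to a local minimum in $[0.310,0.311]$, then increases, and finally decreases to $g(1)=0$. On $[0.310,0.311]$ we have $|g'|<0.003$, and $g(0.31)>0.0004$. Thus $g\ge0$ on $(0,1]$, and $\alpha\ge0.786$.
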